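\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbb{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lW}{\underline{W}}
\newcommand{\uW}{\overline{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Noisy integrate-and-fire equation:\\ uniqueness and sharp convergence rate through blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

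\begin{document}
\maketitle

\begin{abstract}
Solutions of the excitatory integrate-and-fire equation can be continued through blow-up as subsequential limits of a random discharge model with absorption rate $1/\eps$. Whether this continuation is unique was left open.

We prove existence and uniqueness for every positive connectivity and every initial probability measure. The whole regularized family converges. On compact subintervals of the lifespan, blow-ups included, the error is $O(\sqrt\eps)$ and the dependence on the data is Lipschitz. The rate is optimal. The method also gives uniqueness of physical solutions, for arbitrary initial laws, to the mean-field limit of the finite network and to the one-dimensional supercooled Stefan problem.

The difficulty is that solutions are not ordered and that blow-ups can accumulate. We overcome it with a weighted $L^1$ inequality for primitives of the density, in which every blow-up contributes with the favorable sign.
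\end{abstract}

\section{Introduction}

In a large excitatory network, the law $p(t,v)$ of the membrane potential is described by the nonlinear noisy leaky integrate-and-fire (NNLIF) equation \cite{BH}
\begin{equation}\label{nnlif}
\begin{cases}
\p_tp+\p_v[(-v+bN(t))p]-a\p_{vv}p=N(t)\delta_{V_R},\qquad v<V_F,\\
p(t,V_F)=0,\qquad N(t)=-a\p_vp(t,V_F).
\end{cases}
\end{equation}
Throughout, $a>0$, $b>0$ and $\ell:=V_F-V_R>0$. Classical solutions exist for a short time \cite{CGGS}, but the firing rate $N$ may blow up \cite{CCP}. Blow-up is absent from the random discharge model \cite{CP}
\begin{equation}\label{rd}
\p_tp_\eps+\p_v[(-v+bN_\eps)p_\eps]-a\p_{vv}p_\eps=N_\eps\delta_{V_R}-\frac1\eps\one_{v>V_F}p_\eps,
\qquad N_\eps=\frac1\eps\int_{V_F}^\infty p_\eps\,dv,
\end{equation}
posed on $\R$, whose limit as $\eps\to0$ was studied in \cite{LWXZZ} for $b=0$.

Dou, Perthame, Salort and Zhou \cite{DPSZ} treated $b>0$ in the dilated time $d\tau=N\,dt$. For initial densities in $L^2$ with finite second moment, they proved that a subsequence converges to a global solution $(n,Q,\cS)$ of
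\begin{equation}\label{dil}
\p_\tau n+\p_v[(-vQ+b)n]-aQ\p_{vv}n=\delta_{V_R}-\cS,\qquad \tau\ge0,\ v\in\R,
\end{equation}
where formally $Q=1/N$. They left open whether the limit is unique, and whether a bounded interval can contain infinitely many blow-ups. Uniqueness is still listed as open in \cite{HPRS}. Global well-posedness is known for variants in which the noise grows with the activity, so that the dilated equation remains parabolic \cite{DZ,ST,PT}.

The same question arises for the physical solutions of Delarue, Inglis, Rubenthaler and Tanr\'e \cite{DIRT}, who conjectured that they are unique. Without leak and reset one obtains the supercooled Stefan problem. There, uniqueness was proved under various conditions on the initial density \cite{DNS,LS,MS}. Mu\~noz \cite{Mu} showed that short-time uniqueness implies global uniqueness. Blore and Hambly \cite{BlH} obtained uniqueness for bounded densities when the jumps of the minimal solution do not accumulate at $t=0$.

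We use the following notion of solution. The set $\cP(\R)$ of probability measures carries the narrow topology, $\la n,\psi\ra=\int\psi\,dn$, and $M(\tau):=n(\tau,(V_F,\infty))$.

\begin{definition}\label{def}
Let $n\in C([0,\infty);\cP(\R))$, let $Q\geq0$ be a locally finite measure on $[0,\infty)$ without atoms, and let $\cS(\tau)$ be a measurable family of probability measures on $[V_F,\infty)$. The triple is \emph{admissible} with data $n^0$ if, for all $\tau\geq 0$ and all $\psi\in C^2(\R)$ with $\psi'$ compactly supported,
\begin{equation}\label{weak}
\la n(\tau),\psi\ra=\la n^0,\psi\ra+\int_0^\tau\big[b\la n,\psi'\ra+\psi(V_R)-\la\cS,\psi\ra\big]ds+\int_0^\tau\la n,a\psi''-v\psi'\ra\,dQ .
\end{equation}
It is a \emph{weak solution} if moreover $M=0$ $Q$-almost everywhere. It obeys the \emph{discharge rule} if
\begin{equation}\label{rule}
M(\tau)\,\cS(\tau)=\one_{v>V_F}\,n(\tau)\qquad\text{for a.e. }\tau .
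\end{equation}
\end{definition}

The original time, the lifespan, the cumulative firing rate and the law at time $t<T^*$ are
\[
\st(\tau)=Q([0,\tau]),\qquad T^*=\st(\infty),\qquad E(t)=\inf\{\tau:\st(\tau)>t\},\qquad p(t)=n(E(t)).
\]
We set $E=0$ for $t<0$. Then $\st(E(t))=t$ on $[0,T^*)$, and $Q$ is the image of Lebesgue measure under $E$. Blow-up intervals give jumps of $E$. The change of time $E_\eps(t)=\int_0^tN_\eps$ turns \eqref{rd} into an admissible triple $(n_\eps,Q_\eps,\cS_\eps)$ which obeys \eqref{rule} and $M_\eps\,dQ_\eps=\eps\,d\tau$.

\begin{theorem}[Well-posedness]\label{th:main}
Let $n^0\in\cP(\R)$ be arbitrary.

(i) Any two weak solutions with data $n^0$ have the same $Q$, and the same $n(\tau)$ on $(-\infty,V_F)$ for every $\tau\geq0$.

(ii) Exactly one weak solution with data $n^0$ obeys the discharge rule.

(iii) The whole family $(n_\eps,Q_\eps,\cS_\eps)$ converges to it: $n_\eps\to n$ and $\st_\eps\to\st$ locally uniformly in $\tau$, and $\cS_\eps d\tau\to\cS d\tau$ narrowly on every $[0,\tau_0]\times\R$.
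\end{theorem}

In particular the solution of \cite[Theorem 1.1]{DPSZ} is unique. Some rule such as \eqref{rule} is needed in (ii), because the profile above $V_F$ depends on the form of the absorption \cite[Remark 6.2]{DPSZ}.

To quantify the convergence, we set
\[
d(p,q)=\int_\R\big|(p-q)([v,\infty))\big|\,dv,\qquad d_R(p,q)=\int_{V_F-R}^{V_F}\big|(p-q)([v,\infty))\big|\,dv .
\]
Thus $d$ is the Wasserstein distance of order one.

\begin{theorem}[Stability and sharp rate]\label{th:rate}
Let $n^0\in\cP(\R)$, $0<T<T^*$ and $R>0$. There are $c,C>0$ with the following property. Let $(\tilde p_\eps,\tilde E_\eps)$ solve \eqref{rd} with data $\tilde n^0$, where $\eps=0$ stands for the solution of Theorem~\ref{th:main}. If $\sqrt\eps+d(\tilde n^0,n^0)\le c$, then its lifespan exceeds $T$ and
\begin{equation}\label{rate}
\int_0^T\Big(|\tilde E_\eps-E|+d_R(\tilde p_\eps,p)\Big)dt\le C\big(\sqrt\eps+d(\tilde n^0,n^0)\big).
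\end{equation}
For every choice of $a,b,V_R,V_F$, the order $\sqrt\eps$ is attained by some smooth data $\tilde n^0=n^0$.
\end{theorem}

When $b<\ell$ every $T$ is allowed, since $T^*=\infty$ by \cite[Theorem 6.4]{DPSZ}, whose proof uses only \eqref{weak}.

\begin{theorem}[Physical solutions]\label{th:phys}
For every Lipschitz drift and every initial law, the mean-field equation of \cite{DIRT} has at most one physical solution. The same holds for the one-dimensional supercooled Stefan problem.
\end{theorem}

The definitions are recalled in Appendix~\ref{app}. Existence is proved in \cite{DIRT} under the standing assumptions of that paper, and in \cite{LS2} for the Stefan problem. Propagation of chaos was proved in \cite{DIRT} conditionally on uniqueness, so it now holds through blow-ups.

Our proofs use the primitive of the density that appears in the jump rule of \cite{DIRT,DNS}, together with an exponential weight of large rate. Such weights are used in \cite{BlH}, in a linear identity, to compare a solution with a continuous minimal one. The new point is a nonlinear inequality of Kato type, which needs neither an ordering of the solutions nor any continuity of $E$.

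Section~\ref{sec:reg} gives compactness for measure data. Section~\ref{sec:comp} contains the main estimate, from which Section~\ref{sec:uniq} deduces Theorem~\ref{th:main} and \eqref{rate}. In Section~\ref{sec:more} we prove that the rate is optimal and that blow-up intervals can accumulate. Section~\ref{sec:concl} lists what remains open.

\section{Regularized problem and compactness}\label{sec:reg}

For $\eps>0$ and $n^0\in\cP(\R)$, the Duhamel formula and a contraction argument give a unique solution of \eqref{rd}. It is global because $N_\eps\le1/\eps$, and it has a positive density for $t>0$. We always take $\eps\le1$.

By truncation, \eqref{weak} holds whenever $\psi$, $(1+|v|)\psi'$ and $\psi''$ are bounded. By the chain rule, we may also let $\psi$ depend smoothly on continuous functions of $\tau$ of bounded variation, such as $\st(\tau)$.

\begin{proposition}\label{prop:compact}
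Let $\eps_k\to0$ and $n^0_k\to n^0$ in $\cP(\R)$. A subsequence of the corresponding solutions of \eqref{rd} converges, in the sense of Theorem~\ref{th:main}(iii), to a weak solution with data $n^0$ which obeys \eqref{rule}.
\end{proposition}

The following lemma takes the place of the $L^2$ estimate of \cite{DPSZ}.

\begin{lemma}\label{lem:atom}
For a weak solution, $n(\tau,\{V_F\})=0$ both $Q$-a.e.\ and Lebesgue-a.e. Moreover $\cS(\tau)=\delta_{V_F}$ for a.e.\ $\tau$ such that $M(\tau)=0$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\R)$, convex on $(-\infty,0]$, with $\chi'(0)=\chi''(0)=1$. With $z=(v-V_F)/\eta$ and $\psi=\eta\chi(z)$, \eqref{weak} reads
\[
b\int_0^{\tau}\la n,\chi'(z)\ra ds-\int_0^{\tau}\la n,v\chi'(z)\ra dQ+\frac a\eta\int_0^{\tau}\la n,\chi''(z)\ra dQ=O(\eta).
\]
The first two terms are bounded as $\eta\to0$. Since $M=0$ $Q$-a.e., the third is at least $\frac a\eta\int_0^\tau n(\{V_F\})dQ$, so this integral vanishes. The second term then tends to $0$ and the third is nonnegative. The first tends to $b\int_0^\tau n(\{V_F\})ds$, which therefore vanishes too.

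Next let $\psi$ be a test function which is zero on $(-\infty,V_F]$ and positive elsewhere. Then $\la n,\psi\ra$ is Lipschitz, with derivative $b\la n,\psi'\ra-\la\cS,\psi\ra$. This derivative vanishes a.e.\ on the zero set $\{M=0\}$, and so $\la\cS,\psi\ra=0$ a.e.\ there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
We drop the index $k$. All constants are uniform in $k$.

\emph{Step 1. Some mass stays in a fixed half-line.} Choose $A$ with $n^0([-A,A])\ge1/2$. If $N_\eps$ is frozen in the drift only, \eqref{rd} is linear and preserves mass and positivity. Let $q\le p_\eps$ be its solution with data $\one_{[-A,A]}n^0$. The function $\psi=(V_R-v)_+^2$ is nonincreasing, vanishes on $[V_R,\infty)$, and satisfies $a\psi''-v\psi'\le2a+V_R^2-\psi$. Hence $\la q(t),\psi\ra\le C$ for all $t$. It follows that $p_\eps(t,[-A',\infty))\ge1/4$ for some $A'$ and all $t$.

\emph{Step 2. Equicontinuity of $\st_\eps$.} We adapt the duality argument of \cite[Section 3]{DPSZ}. Let $\Psi(\sigma,v)$ solve $\p_\sigma\Psi=a\p_{vv}\Psi-v\p_v\Psi$ with $\Psi(0)=\one_{v>V_F}$. For $\sigma>0$ it is increasing in $v$, with values in $(0,1)$. Therefore $\frac{d}{du}\la p_\eps(u),\Psi(t_1-u)\ra\ge-N_\eps(u)$. For $t_1\in[t+s/2,t+s]$ this gives
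\[
\eps N_\eps(t_1)+E_\eps(t+s)-E_\eps(t)\ge\tfrac14\Psi(t_1-t,-A').
\]
Averaging in $t_1$, we obtain
\begin{equation}\label{lower}
E_\eps(t+s)-E_\eps(t)\ge c(s)>0\qquad\text{for all }t\ge0,\ s>0.
\end{equation}
So the inverse functions $\st_\eps$ are defined on $[0,\infty)$ and are uniformly equicontinuous.

\emph{Step 3. Tightness.} Let $\psi_A(v)=\chi(|v|/A)$, where $\chi$ is smooth and nondecreasing, zero on $[0,1]$ and one on $[2,\infty)$. Since $v\psi_A'\ge0$, for $A>|V_R|$ we have
\[
\la n_\eps(\tau),\psi_A\ra+\int_0^\tau\la\cS_\eps,\psi_A\ra ds\le\la n^0,\psi_A\ra+\frac{C\tau}A+\frac{C\st_\eps(\tau)}{A^2}.
\]

\emph{Step 4. The limit.} By Step 2 and \eqref{weak}, the maps $\la n_\eps,\psi\ra$ are equicontinuous. The theorems of Ascoli and Prokhorov give a convergent subsequence. In the last term of \eqref{weak} the integrand converges uniformly, so the limit is admissible. For continuous $0\le\psi\le\one_{v>V_F}$ we have $\int_0^\tau\la n_\eps,\psi\ra dQ_\eps\le\eps\tau$, so the limit is a weak solution. By Lemma~\ref{lem:atom}, for a.e.\ $\tau$ we have $M_\eps\to M$ and $\one_{v>V_F}n_\eps\to\one_{v>V_F}n$ narrowly. Thus \eqref{rule} passes to the limit.
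\end{proof}

\section{Comparison of two solutions}\label{sec:comp}

We write $\Lambda=bE$. Given $T,X,r,\delta>0$, consider the condition
\begin{equation}\label{sep}
0\le\Lambda(t)\le X,\qquad\Lambda(t)-\Lambda(s)\le\ell-3r\qquad\text{for }0\le s\le t\le\min(s+\delta,T).
\end{equation}
Section~\ref{sec:uniq} shows that weak solutions always satisfy it for suitable $X,r,\delta$.

\begin{proposition}\label{prop:comp}
For $i=1,2$, consider a weak solution ($\eps_i=0$) or a solution of \eqref{rd} ($\eps_i>0$), with data $n^0_i$ and lifespan larger than $T$. If $\Lambda_1$ and $\Lambda_2$ satisfy \eqref{sep}, then
\[
\int_0^T\Big(|E_1-E_2|+d_R(p_1,p_2)\Big)dt\le C\big(d(n^0_1,n^0_2)+\sqrt{\eps_1+\eps_2}\big),
\]
where $C$ depends only on $T,X,r,\delta,R$ and the parameters of the equation.
\end{proposition}

\subsection{Two primitives with opposite monotonicity}

Given an admissible triple, let $\mu(\tau)$ be the image of $n(\tau)$ under $v\mapsto x=V_F+b\tau-v$. In this frame the threshold is a front at $x=b\tau$, the reset point is $b\tau+\ell$, and the drift is $g=V_F+b\tau-x$. Set $F(\tau,x)=\mu(\tau,(-\infty,x])$ and
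\[
\lW=\min(x-b\tau,\ell)-bF,\qquad\uW=\min\big((x-b\tau)_+,\ell\big)-bF .
\]
These functions agree ahead of the front, that is, for $x\geq b\tau$.

\begin{lemma}\label{lem:mono}
Let $0\le\zeta\in C_c^\infty(\R)$. The quantity
\begin{equation}\label{mono}
\int_\R\zeta\,W(\tau)\,dx-b\int_0^\tau\la\mu,a\zeta'+g\zeta\ra\,dQ
\end{equation}
is nonincreasing in $\tau$ for $W=\lW$ and nondecreasing for $W=\uW$. In particular it is constant on $[0,\tau_0]$ if $\zeta$ is supported in $(b\tau_0,\infty)$.
\end{lemma}

\begin{proof}
Let $\Psi(x)=\int_x^\infty\zeta$ and $\psi(\tau,v)=\Psi(V_F+b\tau-v)$. Then $\int\zeta F=\la n,\psi\ra$, and \eqref{weak} gives
\[
d\int\zeta F=\big[\Psi(b\tau+\ell)-\la\cS,\psi\ra\big]d\tau-\la\mu,a\zeta'+g\zeta\ra\,dQ .
\]
The derivative of \eqref{mono} is therefore $b(\la\cS,\psi\ra-\int\zeta)$ for $\lW$, and $b(\la\cS,\psi\ra-\Psi(b\tau))$ for $\uW$. Since $\cS$ is a probability measure on $[V_F,\infty)$, we have $\Psi(b\tau)\le\la\cS,\psi\ra\le\int\zeta$.
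\end{proof}

Substitute $\tau=E(t)$ and keep the same letters. The lemma becomes
\begin{equation}\label{two}
\p_t\lW\le b\,(g\,\p_xF-a\,\p_{xx}F)\le\p_t\uW
\end{equation}
in distributions on $[0,T^*)\times\R$, with the values at $\tau=0$ as initial data.

Here is the formal idea of what follows. Ignore drift and reset, and set $Z=\lW_1-\uW_2$. Then $\p_tZ-a\p_{xx}Z\le a\delta_{\Lambda_2}$, whatever the jumps of either solution. The source feeds $Z_+$ only if $\Lambda_1<\Lambda_2$. In that case $Z$ crosses zero at $\Lambda_1$ with slope one, so $Z_+$ also has a sink $a\delta_{\Lambda_1}$. Against a steep decreasing weight the sink is larger than the source by a large multiple of $\Lambda_2-\Lambda_1$. This gain will absorb the errors due to drift and reset.

\subsection{Reduction to a differential inequality}

Let now $g(t,x)$ be any measurable function which is $L$-Lipschitz in $x$, with $|g(t,0)|\le L$. For $\lambda\ge1$ we set
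\[
\cL=\p_t+g\p_x-a\p_{xx},\qquad\varphi(t,x)=\exp(-\kappa t-\lambda e^{Lt}x),\qquad\|u\|=\int_0^T\!\!\int_{-b-2}^\infty\varphi\,|u|\,dx\,dt,
\]
with the same notation for measures $u(t,dx)dt$. The function $Lx+g$ is bounded below on $\{x\ge-b-2\}$. We can therefore fix $\kappa=\kappa(\lambda)\geq0$ so large that
\begin{equation}\label{weight}
\p_t\varphi+\p_x(g\varphi)+a\p_{xx}\varphi\le-\lambda\varphi\qquad\text{for }x\ge-b-2,
\end{equation}
and so that $t\mapsto\varphi(t,\xi(t)-r)$ is nonincreasing whenever $0<r\le\ell$ and $\xi\ge0$ solves $\dot\xi=g(t,\xi)$.

\begin{proposition}[Weighted inequality]\label{prop:key}
Let $\alpha,\gamma:[0,T]\to[0,X]$ and $m:[0,T]\to[0,b]$ be measurable, and let $\omega=\min(\alpha,\gamma)$. Let $Z,Z^0,f$ be measurable functions bounded by a polynomial in $x$, and let $e(t,dx)dt$ be a locally finite signed measure. Assume that:

(a) in distributions on $[0,T)\times\R$, with initial data $Z^0$ such that $Z^0\le x+b$ for $x\le0$,
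\begin{equation}\label{ineq}
\cL Z\le a\delta_{\gamma(t)}+g\one_{x<\gamma(t)}+\p_xf+e;
\end{equation}

(b) for a.e.\ $t$, $Z(t,\cdot)$ is continuous at $\omega(t)$, and $|Z(t,x)-(x-\alpha(t))|\le m(t)$ for $x\le\omega(t)$;

(c) either $f=0$, or $\omega$ satisfies \eqref{sep} and $f(t,x)=0$ for $x<\omega(t)+\ell$.

\noindent There are $\lambda_0,C_0$, depending only on $a,b,\ell,L,T,X,r,\delta$, such that for $\lambda\ge\lambda_0$
\begin{equation}\label{key}
\lambda\|Z_+\|+\frac{a\lambda}2\|\one_{\alpha<x<\gamma}\|\le\int_\R Z^0_+\varphi(0,x)dx+\|e\|+C_0\|f(\cdot,\cdot+\ell)\|+C_\lambda\Big(\int_0^Tm\,dt\Big)^{1/2}.
\end{equation}
The constant $C_\lambda$ depends on the same quantities and on $\lambda$.
\end{proposition}

We postpone its proof and first deduce the comparison estimate.

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
Let $\omega=\min(\Lambda_1,\Lambda_2)$, which also satisfies \eqref{sep}. Let $J(t)$ be the open interval between $\Lambda_1(t)$ and $\Lambda_2(t)$. In $\cL$ we use the drift of the solution whose front lags behind, $g=V_F+\omega-x$, so that $g_i-g=\Lambda_i-\omega$.

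Put $Z_{12}=\lW_1-\uW_2$ and $f=a(\one_{x>\Lambda_1+\ell}-\one_{x>\Lambda_2+\ell})$. Then
\[
b\,\p_x(F_1-F_2)=\one_{x<\Lambda_2}-f/a-\p_xZ_{12}.
\]
Subtracting the inequalities \eqref{two} and inserting this identity, we obtain \eqref{ineq} with $\gamma=\Lambda_2$ and
\[
e=b(\Lambda_1-\omega)\mu_1-b(\Lambda_2-\omega)\mu_2-gf/a,\qquad Z^0=\min(x,0)-b(F_1-F_2)|_{\tau=0}.
\]
In particular $\int Z^0_+\varphi(0,x)dx\le C_\lambda\,d(n_1^0,n_2^0)$.

Assumption (b) holds with $\alpha=\Lambda_1$ and $m=b\max_iF_i(t,\Lambda_i)$. Indeed, $F_i$ is continuous if $\eps_i>0$. If $\eps_i=0$, it is right-continuous and, by Lemma~\ref{lem:atom}, vanishes on $(-\infty,\Lambda_i]$ for a.e.\ $t$. Also $F_i(t,\Lambda_i)=\eps_iN_{\eps_i}$ when $\eps_i>0$, so $\int_0^Tm\le X(\eps_1+\eps_2)$.

Only the measure $\mu_i$ of the leading solution appears in $e$. Up to a mass $m/b$, it is carried by $\{x\geq\max_i\Lambda_i\}$, where $|\Lambda_1-\Lambda_2|\varphi\le\int_J\varphi\,dx$. Moreover $|f(t,x+\ell)|=a\one_{J}(x)$ a.e. Hence
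\[
\|e\|+C_0\|f(\cdot,\cdot+\ell)\|\le C_1\|\one_J\|+C_\lambda\int_0^Tm\,dt,
\]
with $C_1$ independent of $\lambda$. We add \eqref{key} for $Z_{12}$ and for $Z_{21}$, and fix $\lambda\geq\lambda_0$ with $a\lambda/2\ge2C_1+1$. This gives
\[
\|(Z_{12})_+\|+\|(Z_{21})_+\|+\|\one_J\|\le C\big(d(n_1^0,n_2^0)+\sqrt{\eps_1+\eps_2}\big).
\]
The term $\|\one_J\|$ controls $\int_0^T|E_1-E_2|$. From the definitions,
\begin{equation}\label{FZ}
b|F_1-F_2|\le(Z_{12})_++(Z_{21})_++|\Lambda_1-\Lambda_2|\qquad\text{for }x\ge\omega .
\end{equation}
Finally $p_i([v,\infty))=F_i(V_F+\Lambda_i-v)$, and translating a distribution function by $y$ changes it by $|y|$ in $L^1$. So \eqref{FZ} controls $\int_0^Td_R(p_1,p_2)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

\emph{Step 1. Reduction to $f=0$.} We remove $\p_xf$ with a parametrix supported away from $\omega$. Decrease $\delta$ so that $\delta|g|\le r$ for $0\leq x\leq X+2\ell$. Let $K(\sigma,z)$ be the fundamental solution of $\p_\sigma-a\p_{zz}$, multiplied by a smooth cutoff equal to one near the origin and supported in $\{|\sigma|<\delta,\ |z|<r\}$. Then $(\p_\sigma-a\p_{zz})K=\delta_{(0,0)}+P$ with $P\in C_c^\infty$, and
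\begin{equation}\label{kernel}
\int_\R\big(|\p_zK|+|z\,\p_{zz}K|+|\p_zP|\big)dz\le C\sigma^{-1/2},\qquad\sigma>0.
\end{equation}
Let $\xi=\xi(t;s,y)$ solve $\dot\xi=g(t,\xi)$ with $\xi(s)=y$, and define
\[
H(t,x)=\int_0^t\!\!\int_\R f(s,y)\,\p_zK(t-s,x-\xi)\,dy\,ds .
\]
The flow is bi-Lipschitz, so $H$ has polynomial growth. It satisfies $\cL H=\p_xf+\tilde e$ with zero initial data, where
\[
\tilde e(t,x)=\int_0^t\!\!\int_\R f(s,y)\Big[\p_zP+\big(g(t,x)-g(t,\xi)\big)\p_{zz}K\Big](t-s,x-\xi)\,dy\,ds .
\]
Where these integrands are nonzero, we have $t-s\le\delta$ and $y\ge\omega(s)+\ell$, hence $\xi\ge\omega(s)+\ell-r$. By \eqref{sep} and the choice of $\kappa$, it follows that
\[
x\ge\xi-r\ge\omega(t)+r,\qquad\varphi(t,x)\le\varphi(s,y-r)\le e^{-\lambda(\ell-r)}\varphi(s,y-\ell).
\]
The first inequality shows that $H=0$ for $x<\omega(t)+r$. Since $r\le\ell/3$, the second one and \eqref{kernel} give
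\[
\lambda\|H\|+\|\tilde e\|\le C_0\|f(\cdot,\cdot+\ell)\|,
\]
with $C_0$ independent of $\lambda$. Now $Z-H$ satisfies the assumptions with $(f,e)$ replaced by $(0,e-\tilde e)$. It is thus enough to treat $f=0$.

\medskip
\noindent\emph{Step 2. A convex function of $Z$.} For $0<\eta\le1$, let $\beta$ vanish on $(-\infty,-\eta]$ and satisfy $\beta''=\eta^{-1}\one_{(-\eta,0)}$. Then $0\le\beta'\le1$ and $z_+\le\beta(z)\le z_++\eta/2$. We place $\beta''$ on the negative side because there the dissipation can be computed from (b).

Let $\rho_\theta\geq0$ be a mollifier in $x$ supported in $[-\theta,\theta]$, with $\theta<1/2$. Set $Z_\theta=Z*\rho_\theta$ and $\Theta=\beta'(Z_\theta)$. By (a) and (b), the functions $\beta(Z_\theta)$, $\beta(Z^0_\theta)$ and $\Theta$ vanish for $x\le-b-1-\theta$. We have
\[
\cL Z_\theta\le(a\delta_\gamma+g\one_{x<\gamma}+e)*\rho_\theta+c_\theta,\qquad c_\theta=g\p_xZ_\theta-(g\p_xZ)*\rho_\theta .
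\]
For Lipschitz $g$ and locally integrable $Z$, the commutator lemma \cite[Lemma II.1]{DL} gives $c_\theta\to0$ in $L^1_{\rm loc}$. As $c_\theta$ is bounded by a fixed polynomial, $\|c_\theta\|\to0$.

For fixed $x$, the function $Z_\theta(\cdot,x)$ is the sum of an absolutely continuous function and a nonincreasing one. Since $\beta$ is nondecreasing, the chain rule preserves the inequality. We multiply by $\Theta\varphi$, integrate, drop the nonnegative term at time $T$, and use \eqref{weight}:
\begin{equation}\label{kato}
\lambda\|\beta(Z_\theta)\|+a\int_0^T(D_\theta-B_\theta)dt\le\int\beta(Z^0_\theta)\varphi(0,x)dx+\iint\Theta\varphi\,\big[(g\one_{x<\gamma}+e)*\rho_\theta\big]+\|c_\theta\|,
\end{equation}
where
\[
D_\theta=\eta\int|\p_x\Theta|^2\varphi\,dx,\qquad B_\theta=\int\Theta\varphi\,\rho_\theta(x-\gamma)\,dx .
\]

\medskip
\noindent\emph{Step 3. The dissipation dominates the source.} Fix $t$ for which (b) holds, and set $q=\beta'(Z(t,\omega))$. By continuity, $\Theta\to q$ uniformly on $[\omega-\theta,\omega+\theta]$. We claim that
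\begin{equation}\label{diss}
\liminf_{\theta\to0}D_\theta\ge\varphi(t,\omega)\,(q-2m/\eta).
\end{equation}
We may assume $q>0$, that is $Z(t,\omega)>-\eta$. By (b), the point $x_1=\alpha-\eta-m$ is then smaller than $\omega$, and $\Theta(x_1-\theta)=0$. Moreover
\[
\omega-x_1\le\eta q+2m .
\]
For $q=1$ this follows from $\omega\le\alpha$. For $q<1$ it follows from $\eta q=Z(t,\omega)+\eta\ge\omega-\alpha-m+\eta$. Since $\varphi$ decreases in $x$, the Cauchy--Schwarz inequality on $[x_1-\theta,\omega]$ yields
\[
\liminf_{\theta\to0}D_\theta\ge\varphi(t,\omega)\frac{\eta q^2}{\eta q+2m},
\]
which implies \eqref{diss}.

If $\gamma\le\alpha$, then $B_\theta\to q\varphi(t,\omega)$. If $\alpha<\gamma$, then $q\ge1-m/\eta$ and $\limsup B_\theta\le\varphi(t,\gamma)$. We also have $\varphi(t,\omega)\le1$ and $-\p_x\varphi\ge\lambda\varphi$. In both cases, therefore,
\begin{equation}\label{gain}
\liminf_{\theta\to0}(D_\theta-B_\theta)\ge\big(\varphi(t,\alpha)-\varphi(t,\gamma)\big)_+-\frac{3m}\eta\ge\lambda\int\one_{\alpha<x<\gamma}\,\varphi\,dx-\frac{3m}\eta .
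\end{equation}

\medskip
\noindent\emph{Step 4. Conclusion.} By (b), $\Theta=0$ for $x\le\omega-\eta-m-\theta$. Hence
\[
\limsup_{\theta\to0}\int\Theta\varphi\,\big[(g\one_{x<\gamma})*\rho_\theta\big]dx\le L(1+X)\int\one_{\alpha<x<\gamma}\,\varphi\,dx+C_\lambda(\eta+m).
\]
This integral and $B_\theta$ are bounded uniformly in $t$ and $\theta$, so Fatou's lemma applies in \eqref{kato}. Together with \eqref{gain}, it gives
\[
\lambda\|Z_+\|+\big(a\lambda-L(1+X)\big)\|\one_{\alpha<x<\gamma}\|\le\int Z^0_+\varphi(0,x)dx+\|e\|+C_\lambda\Big(\eta+\frac1\eta\int_0^Tm\,dt\Big).
\]
We take $\lambda_0=\max(1,2L(1+X)/a)$ and $\eta^2=(bT)^{-1}\int_0^Tm$, or let $\eta\to0$ if this integral vanishes. This proves \eqref{key}. \qed

\section{Uniqueness and passage to the limit}\label{sec:uniq}

\subsection{The size of the jumps}

We now verify \eqref{sep}. Part (ii) below is a strict version of \cite[Corollary 6.3(iii)]{DPSZ}, valid for all weak solutions.

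\begin{lemma}\label{lem:jump}
Consider a weak solution.

(i) If $\lW(\tau_1,\cdot)\le0$ for some $\tau_1\geq0$, then $Q([\tau_1,\infty))=0$.

(ii) Every jump of $\Lambda$ in $[0,T^*)$ is smaller than $\ell$. Consequently, for each $T<T^*$ there are $X,r,\delta$ for which \eqref{sep} holds, even if negative times are allowed.
\end{lemma}

\begin{proof}
(i) After a shift we may take $\tau_1=0$. Suppose that $T^*>0$, and let $0<T<T^*$. With $g=V_F+\Lambda-x$, the first inequality in \eqref{two} reads
\[
\cL\lW\le a\delta_{\Lambda+\ell}+g\one_{x<\Lambda+\ell}.
\]
Proposition~\ref{prop:key} applies with $Z=\lW$, $\alpha=\Lambda$, $\gamma=\Lambda+\ell$ and $f=e=m=0$. It gives $\|\one_{\Lambda<x<\Lambda+\ell}\|=0$, which is false.

(ii) If the jump at $t$ is at least $\ell$, then $Q$ vanishes on $[\tau_1,\tau_1+\ell/b]$, where $\tau_1=E(t-)$. By Lemma~\ref{lem:mono},
\[
\lW(\tau_1,x)\le\uW(\tau_1,x)\le\uW(\tau_1+\ell/b,x)\le0\qquad\text{for }x\le b\tau_1+\ell .
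\]
For larger $x$, the function $\lW(\tau_1,\cdot)$ is nonincreasing. So (i) applies and gives $T^*=t$, a contradiction. The last assertion follows from the compactness of $[0,T]$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

(i) Consider two weak solutions with the same data and $T_1^*\le T_2^*$. By Lemma~\ref{lem:jump} and Proposition~\ref{prop:comp}, $E_1=E_2$ and $p_1=p_2$ a.e.\ on $[0,T_1^*)$. Set $\tau_*=E_1(T_1^*-)$. Then on $[0,\tau_*)$ we have $Q_1=Q_2$, and $n_1=n_2$ $Q_1$-a.e.

Suppose that $\tau_*<\infty$. Then $Q_1([\tau_*,\infty))=0$, so $\lW_1(\tau_*,\cdot)\le0$ as in the previous proof. The last statement of Lemma~\ref{lem:mono} gives $\lW_2(\tau_*,x)=\lW_1(\tau_*,x)$ for $x>b\tau_*$. For $x\le b\tau_*$ we have $\lW_2(\tau_*,x)\le0$ by definition. Lemma~\ref{lem:jump}(i) then gives $Q_2([\tau_*,\infty))=0$.

In all cases $Q_1=Q_2=:Q$, and $n_1=n_2$ $Q$-a.e. Using Lemma~\ref{lem:mono} again, $F_1(\tau,x)=F_2(\tau,x)$ for all $\tau$ and all $x>b\tau$. This proves (i).

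(ii) Existence is Proposition~\ref{prop:compact}. If two weak solutions obey \eqref{rule}, then (i) and Lemma~\ref{lem:atom} give $M_1=M_2=:M$ and $n_1-n_2=M(\cS_1-\cS_2)$ for a.e.\ $\tau$. For $\psi\in C_c^\infty(\R)$ set $u(\tau)=\la n_1-n_2,\psi(\cdot-b\tau)\ra$. The $dQ$ terms in \eqref{weak} cancel, so $u$ is Lipschitz and
\[
u'=-\la\cS_1-\cS_2,\psi(\cdot-b\tau)\ra .
\]
Hence $u=-Mu'$ and $uu'\le0$ a.e. Since $u(0)=0$, we get $u=0$. Thus $n_1=n_2$, and $\cS_1=\cS_2$ a.e.\ by \eqref{weak}.

(iii) This follows from (ii) and Proposition~\ref{prop:compact}. \qed

\subsection{Proof of the estimate \eqref{rate}}

Fix $T'\in(T,T^*)$. By Lemma~\ref{lem:jump}, there are $r>0$ and $0<\delta\le T'-T$ such that $\Lambda(t)-\Lambda(s)\le\ell-3r$ whenever $s\le t\le\min(s+3\delta,T')$.

By Proposition~\ref{prop:compact} and uniqueness, there is $c>0$ such that $|\tilde\st_\eps-\st|\le\delta/2$ on $[0,E(T')]$ whenever $\eps>0$ and $\sqrt\eps+d(\tilde n^0,n^0)\le2c$. Letting $\eps\to0$, the same holds for $\eps=0$ and $d(\tilde n^0,n^0)\le c$. So the perturbed lifespan exceeds $T$, and
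\[
E(t-\delta)\le\tilde E_\eps(t)\le E(t+\delta)\qquad\text{for }0\le t\le T.
\]
Both $bE$ and $b\tilde E_\eps$ therefore satisfy \eqref{sep} with $X=\Lambda(T')$, and Proposition~\ref{prop:comp} gives \eqref{rate}. \qed

\section{Further properties of the solution}\label{sec:more}

\subsection{Optimality of the rate}

\begin{proposition}\label{prop:sharp}
Assume that $M=0$ on $[0,E(T)]$ for some $T\in(0,T^*)$. Then there is $c>0$ such that the solutions of \eqref{rd} with the same data satisfy $\int_0^T|E_\eps-E|\,dt\ge c\sqrt\eps$ for all small $\eps$.
\end{proposition}

If $n^0$ is smooth with compact support in $(-\infty,V_F)$, then \eqref{nnlif} has a classical solution for a short time \cite{CGGS}. Continued by Theorem~\ref{th:main}, it is a weak solution. The assumption thus holds for small $T$, and the proposition completes the proof of Theorem~\ref{th:rate}.

\begin{proof}
By the previous section, $E_\eps(T)$ is bounded for small $\eps$. We measure the overshoot at firing by
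\[
\Gamma_\eps=\int_0^{E_\eps(T/2)}\la\cS_\eps,\min(v-V_F,1)\ra\,d\tau .
\]

\emph{Step 1. The overshoot is at least of order $\sqrt\eps$.} Choose $t'\in[T/4,T/2]$ with $N_\eps(t')\le4E_\eps(T)/T$, and set $\tau'=E_\eps(t')$. Then $M_\eps(\tau')\le C\eps$, and $\tau'\ge c$ by \eqref{lower}.

Let $\chi$ be nondecreasing, zero on $(-\infty,0]$, equal to $z^2/2$ on $[0,1]$, smooth on $(0,\infty)$ and constant on $[2,\infty)$. Since $n_\eps$ has a density, we may test with $\chi(z)$, where $z=(v-V_F)/\sqrt\eps$. We use $n_\eps dQ_\eps=\eps\cS_\eps d\tau$ on $\{v>V_F\}$ and drop two nonnegative terms, which gives
\[
\int_0^{\tau'}\la\cS_\eps,a\chi''(z)-\chi(z)\ra d\tau\le C\sqrt\eps .
\]
For $z>0$ we have $a\chi''-\chi\ge a-C\min(z,1)$. Hence $\int_0^{\tau'}\la\cS_\eps,\min(z,1)\ra d\tau\ge c$ for small $\eps$, and so $\Gamma_\eps\ge c\sqrt\eps$.

\emph{Step 2. The error controls the overshoot.} Let $\Psi(t,y)$ solve $\p_t\Psi-y\p_y\Psi+a\p_{yy}\Psi=0$, with smooth nondecreasing data at time $T$ equal to $0$ for $y\le V_F$ and to $1$ for $y\ge V_F+1$. Then $\p_y\Psi>0$ for $t<T$.

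For an admissible triple, define $I\geq0$ by $dI=d\tau-I\,dQ$ and $I(0)=0$. Testing with $\psi(\tau,v)=\Psi(\st(\tau),v-bI(\tau))$ gives
\begin{equation}\label{ident}
\la n,\psi\ra\big|_{\tau=E(T)}+\int_0^{E(T)}\la\cS,\psi-\psi(\tau,V_F)\ra d\tau+\mathcal J=\la n^0,\Psi(0)\ra,
\end{equation}
where $\mathcal J=\int_0^{E(T)}k(\st,I)d\tau$ and $k(t,j)=\Psi(t,V_F-bj)-\Psi(t,V_R-bj)$. The primitive $\bar k(t,j)=\int_0^jk(t,j')dj'$ vanishes for $j=0$, and also for $t=T$, $j\ge0$. Integrating $d[\bar k(\st,I)]$ therefore gives
\[
\mathcal J=\int_0^T(jk-\p_t\bar k)\big(t,I(E(t))\big)dt,\qquad I(E(t))=E(t)-\int_0^te^{s-t}E(s)ds .
\]
Hence $|\mathcal J_\eps-\mathcal J|\le C\int_0^T|E_\eps-E|$.

For the limit solution, the first two terms of \eqref{ident} vanish by the assumption and Lemma~\ref{lem:atom}. For the regularized solution, their sum is at least $c\Gamma_\eps$. So $c\Gamma_\eps\le\mathcal J-\mathcal J_\eps$, and Step 1 concludes the proof.
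\end{proof}

\subsection{Accumulation of blow-up intervals}

The next example answers the second question of \cite{DPSZ}. It adapts a Laplace transform criterion given in \cite[Section 3]{BlH} for the Stefan problem.

\begin{proposition}
There is a bounded, compactly supported density $n^0$ such that $\{M>0\}$ has infinitely many connected components in every interval $(0,\tau_0)$.
\end{proposition}

\begin{proof}
Let $x_k=1/k!$ and $n^0(V_F-x)=\frac5b\sum_{k\ge k_0}\one_{[x_k/2,x_k]}(x)$ for $x<1$. We take $k_0$ large and spread the remaining mass uniformly on $1\le x\le2$. If the conclusion fails, there is $\tau_1>0$ such that either $M>0$ on all of $(0,\tau_1]$, or $M=0$ on all of it.

In the first case $Q([0,\tau_1])=0$, and Lemma~\ref{lem:mono} gives $\uW(0,x)\le\uW(\tau_1,x)\le0$ for $x\le b\tau_1$. But $\uW(0,x_k/2)\ge x_k/2-5x_{k+1}>0$ for large $k$.

In the second case $\cS=\delta_{V_F}$ a.e.\ on $(0,\tau_1)$. Testing with $\exp(\lambda(v-V_F-b\tau)-a\lambda^2\st(\tau))$, cut off above $V_F+1$, we obtain
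\[
\la n^0,e^{\lambda(v-V_F)}\ra\le e^{-\lambda b\tau_1}+\frac1{\lambda b}+\frac1{a\lambda}\sup_{\tau\le\tau_1}\la n(\tau),|v|e^{\lambda(v-V_F)}\ra .
\]
By \cite[Theorem 1.1]{DPSZ} and uniqueness, $n$ is bounded in $L^2(\R)$ on $[0,\tau_1]$. The right side is thus $(1+o(1))/(\lambda b)$ as $\lambda\to\infty$. For $\lambda=1/x_k$, the left side is at least $5(e^{-1/2}-e^{-1})/(\lambda b)>1.1/(\lambda b)$, a contradiction.
\end{proof}

\section{Conclusions and discussion}\label{sec:concl}

The dilated equation \eqref{dil}, the location of $\cS$ and the relation $MQ=0$ determine the dynamics below the threshold for all $\tau$ and all data. The random discharge model approximates this dynamics at order $\sqrt\eps$, and blow-ups cause no loss in this order.

Some questions are not settled here. When $T^*<\infty$, we obtain convergence for all $\tau$, but a rate only on $[0,T]$ with $T<T^*$. We do not prove that $Q$ is a function. Nor do we exclude that blow-ups accumulate at a positive time, which cannot happen in the Stefan problem \cite{Mu}.

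\appendix
\section{Physical solutions: proof of Theorem~\ref{th:phys}}\label{app}

Let $h$ be Lipschitz, let $B$ be a Brownian motion and let $V_{0-}\le V_F$ be independent of $B$. In our notation, the equation of \cite{DIRT} is
\[
V_t=V_{0-}+\int_0^th(V_s)ds+\sqrt{2a}\,B_t+bE(t)-\ell\cN_t,\qquad E(t)=\mathbb E\,\cN_t<\infty,\qquad b<\ell .
\]
The processes are c\`adl\`ag and adapted, and $E(0-)=0$. The integer $\cN_t$ counts the firing times in $[0,t]$, that is, the times $s$ at which $V_{s-}+b\Delta E(s)\ge V_F$. In the Stefan problem $b>0$ is arbitrary, usually $h=0$, and the particle is removed at its first firing time. All laws then refer to the particles not yet removed.

A solution is \emph{physical} if each jump of $E$ equals $\inf\{\eta>0:\mathbb P(V_{t-}+b\eta\ge V_F)<\eta\}$. We use only the consequence
\begin{equation}\label{phys}
\mathbb P(V_{t-}+b\eta\ge V_F)\ge\eta\qquad\text{for }0\le\eta<\Delta E(t).
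\end{equation}
Here a neuron keeps its overshoot when it is reset, whereas \eqref{dil} spreads the neurons that fire in a blow-up uniformly. The result is therefore not a special case of Theorem~\ref{th:main}.

It suffices to prove that $E$ is unique, since $V$ then solves a Lipschitz equation between firing times. Below, sums run over $k\ge0$ for the network, and reduce to the term $k=0$ for the Stefan problem.

\medskip
\noindent\emph{Step 1. The two inequalities.} Let $\Lambda=bE$ and $Y_t=V_F+\Lambda(t)-V_t$. Then $Y_t>\Lambda(t)$, the drift of $Y$ is $g(t,x)=-h(V_F+\Lambda(t)-x)$, and $Y$ fires when $Y_{t-}\le\Lambda(t)$. Let $\mu$ be its law, $F$ its distribution function, and $\hat F(x)=\sum_kF(x-k\ell)$.

For $0\le\zeta\in C_c^\infty(\R)$ and $\Psi(x)=\int_x^\infty\zeta$, It\^o's formula applied to $\sum_k\Psi(Y_t+k\ell)$ gives
\[
d\int\zeta\hat F=-\la\mathcal A,\zeta\ra dt-\mathbb E[\Psi(Y_{t-})d\cN_t],\qquad\mathcal A:=\sum_k(g\mu)(\cdot-k\ell)-a\p_{xx}\hat F .
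\]
We claim that, for $s<t$ and also for $s=0-$,
\[
\int_{\Lambda(s)}^{\Lambda(t)}\Psi(y)dy\le b\,\mathbb E\int_{(s,t]}\Psi(Y_{u-})d\cN_u\le\big(\Lambda(t)-\Lambda(s)\big)\int\zeta .
\]
The upper bound follows from $\Psi\le\int\zeta$. For the lower bound, the continuous part of $d\Lambda$ is handled by the inequality $\Psi(Y_{u-})\ge\Psi(\Lambda(u))$, valid at firing times. At a jump time $u$, the firing particles have total mass $\Delta\Lambda(u)/b$. By \eqref{phys}, a mass at least $z/b$ of them lies in $\{Y_{u-}\le\Lambda(u-)+z\}$, for each $z<\Delta\Lambda(u)$. Since $\Psi$ is nonincreasing, their contribution is at least $\int_{\Lambda(u-)}^{\Lambda(u)}\Psi$. This proves the claim.

Consequently, $\lW=x-\Lambda-b\hat F$ and $\uW=(x-\Lambda)_+-b\hat F$ satisfy
\[
\p_t\lW\le b\mathcal A\le\p_t\uW,
\]
with the values at $t=0-$ as initial data.

\medskip
\noindent\emph{Step 2. Comparison.} Take two physical solutions with the same initial law, and fix $T>0$. Define $\omega$, $J$ and $Z_{ij}$ as in the proof of Proposition~\ref{prop:comp}, and let $X$ bound both $\Lambda_i(T)$. Set
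\[
g=-h(V_F+\omega-x),\qquad G_k(x)=g(x-k\ell)-g(x),\qquad\Phi=F_1-F_2,\qquad\hat\Phi=\hat F_1-\hat F_2 .
\]
By Step 1, $Z_{12}$ satisfies (a) and (b) of Proposition~\ref{prop:key} with $\alpha=\Lambda_1$, $\gamma=\Lambda_2$, $m=0$, $Z^0=\min(x,0)$ and
\begin{align*}
f&=b\sum_kG_k\,\Phi(\cdot-k\ell),\\
e&=b\sum_k\big[(g_1-g)\mu_1-(g_2-g)\mu_2\big](\cdot-k\ell)-b\sum_k(\p_xG_k)\,\Phi(\cdot-k\ell).
\end{align*}
Since $G_0=0$, we have $f=0$ in the Stefan problem. For the network, $f=0$ for $x<\omega+\ell$, and the jumps of $\Lambda_i$ are at most $b<\ell$. So (c) holds in both cases.

We have $|G_k|\le Lk\ell$, $|\p_xG_k|\le2L$, $|g_i-g|\le L(\Lambda_i-\omega)$ and $\varphi(t,x+k\ell)\le e^{-k\ell}\varphi(t,x)$. Hence, with constants independent of $\lambda$,
\[
\|e\|+\|f(\cdot,\cdot+\ell)\|\le C\big(\|\Phi\|+\|\one_J\|\big).
\]
Either $\Phi=\hat\Phi$ or $\Phi=\hat\Phi-\hat\Phi(\cdot-\ell)$, so $\|\Phi\|\le2\|\hat\Phi\|$. The function $\hat\Phi$ vanishes for $x\le\omega$, and \eqref{FZ} holds with $\hat\Phi$ in place of $F_1-F_2$. Also $|\Lambda_1-\Lambda_2|\int_\omega^\infty\varphi\,dx\le(X+1)\int_J\varphi\,dx$. Thus $\|\Phi\|\le C\mathcal D$, where
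\[
\mathcal D=\|(Z_{12})_+\|+\|(Z_{21})_+\|+\|\one_J\|<\infty .
\]
Adding \eqref{key} for $Z_{12}$ and $Z_{21}$ gives $\lambda\min(1,a/2)\mathcal D\le C\mathcal D$. For large $\lambda$ this forces $\mathcal D=0$, so $E_1=E_2$ a.e.\ on $[0,T]$. Since $T$ is arbitrary and both functions are right-continuous, $E_1=E_2$. \qed

\end{document}
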